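\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ddd}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\Ch}{\mathrm{Ch}^{b}}
\newcommand{\Linf}{L^{\langle-\infty\rangle}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\title{Coarse assembly in algebraic $K$- and $L$-theory and the bounded Borel conjecture}
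\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the coarse assembly maps in algebraic $K$-theory and $L$-theory, with coefficients in any additive category (with involution), are equivalences for every metric space of bounded geometry. We deduce the bounded Borel conjecture: uniformly contractible manifolds of bounded geometry and dimension at least five are boundedly rigid. The proof uses a transfer to the space of all paths of bounded speed and a probabilistic decomposition of the shift flow on this space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Coarse assembly maps}

Given a metric space $X$ and a small additive category $\bA$, one can form the category $\bV(X)$ of $X$-controlled objects of $\bA$. Its objects are families $(A_x)_{x\in X}$. Its morphisms are matrices $(f_{yx})$ such that $d(x,y)$ is bounded on the non-zero entries. An involution on $\bA$ induces one on $\bV(X)$. The $K$-theory and the $L$-theory of $\bV(X)$ are coarse homology theories. Starting from Hilbert spaces and completing to a $C^*$-category, one obtains coarse topological $K$-homology instead. Bunke's homotopy theory of $*$-categories \cite{Bun} provides foundations for constructions of this kind.

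The basic question about such a theory is whether it can be computed from local data, i.e., whether its assembly map is an equivalence. We answer this question for the algebraic theories on all spaces of bounded geometry. Here metrics may take the value $\infty$, and $X$ has \emph{bounded geometry} if for every $r$ the cardinalities of the $r$-balls are uniformly bounded.

We use the description of the assembly map as a forget-control map. Let $\nat=\{1,2,\dots\}$, let $\|-\|$ denote the $\ell^1$-norm, and let $\Prob(X)$ be the set of finitely supported probability measures on $X$. The Rips complex $P_r(X)$ consists of the measures whose support has diameter at most $r$.

\begin{ddd}\label{def:O}
An object of $\cO(X)$ is a family $(A_s)_{s\in S}$ of objects of $\bA$ with positions $(p_s,t_s)$ in $P_r(X)\times\nat$, for some $r$. We require that for all $x$ and $t$ only finitely many $s$ satisfy $x\in\supp p_s$ and $t_s=t$.

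A morphism is a matrix $(f_{s's})$ whose non-zero entries satisfy:
\begin{enumerate}
\item The diameter of $\supp p_s\cup\supp p_{s'}$ and the number $|t_s-t_{s'}|$ are bounded.
\item For every $\epsilon>0$ there is $t$ such that $t_s\ge t$ implies $\|p_s-p_{s'}\|\le\epsilon$.
\end{enumerate}
\end{ddd}

Let $E$ be one of the following functors.
\begin{enumerate}
\item[(K)] A spectrum-valued localizing invariant of small stable $\infty$-categories which preserves filtered colimits, e.g., non-connective algebraic $K$-theory. We evaluate it on an additive category through the category $\Ch$ of bounded chain complexes.
\item[(L)] The quadratic $L$-theory $\Linf$ of additive categories with involution. In this case we assume that $\bA$ has an involution.
\end{enumerate}
In both cases $E$ preserves filtered colimits and sends Karoubi filtrations to fibre sequences, see \cite{CP} and \cite[Thm.~5.1]{BL} for case (L). The objects of $\cO(X)$ with bounded $t_s$ form a Karoubi filtering subcategory equivalent to $\bV(X)$. Let $\cO^\infty(X)$ be the quotient. The \emph{coarse assembly map} is the boundary map
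\[
\mu:\Sigma^{-1}E(\cO^\infty(X))\to E(\bV(X))\ .
\]

\begin{theorem}\label{thm:main}
If $X$ has bounded geometry, then $\mu$ is an equivalence, in both cases {\rm(K)} and {\rm(L)} and for every $\bA$.
\end{theorem}

\begin{remark}\label{rem:lf}
Assume that $X$ is countable. Assume further that $E=K$, or that $E=\Linf$ and $\bA$ is the category of finitely generated free abelian groups. Then the domain of $\mu$ is the locally finite homology of the Rips complexes \cite{CP,Wei,BE}. Indeed, the germs at infinity form an excisive and homotopy invariant functor of the complex. It has the correct values on discrete sets since $E$ preserves the relevant products \cite{Car,CP}. For the same reason the variants of the decay condition in these references give the same groups. So Theorem \ref{thm:main} says that
\begin{equation}\label{eq:lf}
\colim_r H^{\mathrm{lf}}_*(P_r(X);E(\bA))\cong \pi_*E(\bV(X))\ .
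\end{equation}
We use this reformulation only for the applications.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} was known for spaces of finite asymptotic dimension \cite{Bar,CG}. It was extended to spaces of finite decomposition complexity by Guentner, Tessera and Yu \cite{GTY} in $L$-theory, and by Ramras, Tessera and Yu \cite{RTY} in $K$-theory. See \cite{BEKW,BE} for general coarse homology theories. All spaces of finite decomposition complexity embed coarsely into Hilbert space. Theorem \ref{thm:main} has no such restriction and applies, e.g., to all expanders.
\end{remark}

\begin{remark}
The analogue for $C^*$-categories is the coarse Baum--Connes conjecture, which is false. Surjectivity fails by \cite{HLS}. The recent preprints \cite{OAa,OAb} give counterexamples to injectivity for the reduced and the maximal completion. Remark \ref{rem:cstar} explains which step of our proof does not survive completion.
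\end{remark}

\subsection{Bounded rigidity}

A Riemannian manifold $M$ is \emph{uniformly contractible} if for every $r$ there is $R$ such that every $r$-ball contracts inside the concentric $R$-ball. It has bounded geometry if it is complete with bounded curvature and positive injectivity radius. A homotopy equivalence to $M$ is \emph{bounded} if it has an inverse and homotopies whose tracks, measured in $M$, have uniformly bounded diameter.

Let $M$ be a uniformly contractible Riemannian manifold of bounded geometry with $\dim M\ge5$. The following statement is the bounded Borel conjecture.

\begin{theorem}\label{thm:borel}
Every bounded homotopy equivalence from a topological manifold without boundary to $M$ is boundedly homotopic to a homeomorphism. In particular, every coarse equivalence between two such Riemannian manifolds is at bounded distance from a homeomorphism.
\end{theorem}

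\begin{remark}
For manifolds of finite decomposition complexity this is the bounded rigidity theorem of \cite{GTY}. By an example of Dranishnikov, Ferry and Weinberger \cite{DFW} one cannot omit the assumption of bounded geometry.
\end{remark}

\subsection{The method}

We must show that $E(\cO(X))\simeq0$. Following Farrell and Jones \cite{FJ} and Bartels, L\"uck and Reich \cite{BLR,BL}, we transfer classes to a flow space. In their work the flow space consists of geodesics, and curvature provides control of the transfer. We use all paths of bounded speed. Control is then automatic, because changing a path near its end does not change its distant past.

The price is that the flow space is infinite-dimensional, so that the existing theory of long thin covers \cite{KR} does not apply. Our replacement is Theorem \ref{thm:decomposition}. It rests on two observations. First, after averaging distance functions along a path, every path is close to one of only exponentially many discrete paths, and the exponent does not depend on the precision. A probabilistic argument then assigns to each path weights on $X$ which change on a time scale $m$ but have total mass $o(m)$. Second, such weights mark a sparse set of times on each flow line. A sparse set has long gaps, and this suffices to cut the flow space into three manageable pieces.

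\begin{remark}
Several ingredients have precedents. Covers by sets with bounded orbit pieces define the dynamic asymptotic dimension of \cite{GWY}. Bounding dimension per unit of time by a count of orbits is a theme of mean dimension theory \cite{LW}. As far as we understand it, a related loss of dimension for long cyclic chains underlies the proof of the Bass conjecture in \cite{OAc}. Exponential weights of distance functions are used as in \cite{BCG}, and selecting the elements of smallest random rank is the device of \cite{Bro}. Transfers without a bound on the dimension of the fibre appear in \cite{BKW}. The form on an endomorphism complex in Section \ref{sec:L} and its control by unordered pairs come from \cite{BL}.
\end{remark}

\section{The flow space}\label{sec:flow}

In this section we introduce the flow space and approximate its points by discrete paths. We start with a reduction.

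\begin{lem}\label{lem:graph}
In order to prove Theorem \ref{thm:main} it suffices to show $E(\cO(X))\simeq0$ when $X$ is the vertex set of a graph of bounded degree with the path metric.
\end{lem}

\begin{proof}
The cofibre of $\mu$ is $E(\cO(X))$. Let $X_r$ be the graph on $X$ whose edges join points at distance at most $r$. It has bounded degree, and $\cO(X)$ is the increasing union of the categories $\cO(X_r)$.
\end{proof}

Until the end of Section \ref{sec:L} we assume that $X$ is such a graph. It need not be connected. We fix a total order on $X$. We write $a_+:=\max(a,0)$. For non-zero vectors we will repeatedly use
\begin{equation}\label{eq:normalize}
\Big\|\frac{g}{\|g\|}-\frac{g'}{\|g'\|}\Big\|\le\frac{2\|g-g'\|}{\|g\|}\ .
\end{equation}

A \emph{step function} is a right-continuous map $\gamma$ from an interval to $X$ with finitely many jumps on each bounded subinterval. We let $\var(\gamma;I)$ be the sum of the jump lengths $d(\gamma(t-),\gamma(t))$ for $t$ in $I$. For step functions on $\R$ we set
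\[
(\phi_t\gamma)(s):=\gamma(s+t)\ ,\qquad d_{\FS}(\gamma,\gamma'):=\int_{\{s\,:\,\gamma(s)\ne\gamma'(s)\}}e^{-|s|}\,ds\ .
\]
Then $d_{\FS}(\phi_t\gamma,\phi_t\gamma')\le e^{|t|}d_{\FS}(\gamma,\gamma')$. Fix $C$ in $\nat$.

\begin{ddd}
The \emph{flow space} $\FS=\FS_C$ is the metric space of step functions $\gamma:\R\to X$ with $\var(\gamma;[s,t])\le t-s+C$ for all $s\le t$.
\end{ddd}

A map $F$ from $\FS$ to a normed space has \emph{speed} at most $a$ if $\|F(\phi_t\gamma)-F(\gamma)\|\le a|t|$ for all $\gamma,t$. A map $F:\FS\to\ell^1(X)$ is \emph{local} if $F(\gamma)$ is supported within a uniformly bounded distance of $\gamma(0)$.

A \emph{discrete path} is a step function on $\R$ which jumps only at integers, each time by at most $C+2$. A step function is \emph{tame} if $d(\gamma(s),\gamma(t))\le(C+2)(|s-t|+1)$ for all $s,t$. Discrete paths and elements of $\FS$ are tame. For $\gamma$ in $\FS$ we define a random discrete path by
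\[
\gamma^\sharp(t):=\gamma(z+U_z)\qquad\text{for }z\in\Z,\ t\in[z,z+1)\ ,
\]
where the $U_z$ are independent and uniformly distributed in $[0,1)$.

\begin{prop}\label{prop:smooth}
For every $\eta>0$ there exist $R$ and a uniformly continuous map $p$ from the tame step functions to $\Prob(X)$ such that:
\begin{enumerate}
\item $p(\gamma)$ depends only on $\gamma|_{[0,R]}$ and is supported within distance $R$ of $\gamma(0)$.
\item For all $\gamma$ in $\FS$ and $t$ in $\R$ we have $\mathbb{E}\|p(\phi_t\gamma^\sharp)-p(\phi_t\gamma)\|\le\eta/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Since the degree is bounded, there is $\beta>0$ with $\sum_ve^{-\beta d(x,v)/2}\le2$ for all $x$. For $A$ in $\nat$ and tame $\gamma$ we set
\[
f_\gamma(v):=\frac1A\int_0^Ad(v,\gamma(s))\,ds\ ,\qquad g_\gamma:=e^{-\beta f_\gamma}\ ,\qquad \hat p(\gamma):=\frac{g_\gamma}{\|g_\gamma\|}\ .
\]
Only vertices $v$ in the component of $\gamma$ matter. For them $|f_\gamma(v)-d(v,\gamma(0))|\le A':=(C+2)(A+1)$. Hence $e^{-\beta A'}\le\|g_\gamma\|<\infty$.

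Let $\gamma$ be in $\FS$ and put $\xi(v):=f_{\phi_t\gamma^\sharp}(v)-f_{\phi_t\gamma}(v)$. This is the average over $[t,t+A]$ of a function bounded by $C+1$. The contributions of the intervals $[z,z+1)$ are independent. They have mean zero, except for at most two incomplete intervals. Therefore
\[
|\xi(v)|\le C+1\ ,\qquad \mathbb{E}|\xi(v)|\le3(C+1)A^{-1/2}\ .
\]
By \eqref{eq:normalize} we get
\begin{align*}
\mathbb{E}\|\hat p(\phi_t\gamma^\sharp)-\hat p(\phi_t\gamma)\|
&\le2\sum_v\hat p(\phi_t\gamma)(v)\,\mathbb{E}|e^{-\beta\xi(v)}-1|\\
&\le 6\beta(C+1)e^{\beta(C+1)}A^{-1/2}\ .
\end{align*}
We choose $A$ such that this is at most $\eta/4$.

Let $p(\gamma)$ be the normalization of $(g_\gamma-\epsilon)_+$. The truncation removes a mass of at most $\sum_v\sqrt{\epsilon g_\gamma(v)}\le2\sqrt{\epsilon}\,e^{\beta A'/2}$. So for small $\epsilon>0$ we have $\|p(\gamma)-\hat p(\gamma)\|\le\eta/8$ for all tame $\gamma$. This gives (2), and (1) holds for large $R$.

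If $d_{\FS}(\gamma,\gamma')$ is small, then the two functions agree on most of $[0,A]$. By tameness they are a bounded distance apart on all of $[0,A]$. Hence $f_\gamma-f_{\gamma'}$ is uniformly small. This shows uniform continuity.
\end{proof}

\section{Sparse weights}\label{sec:weights}

The next proposition is the central step of the proof. Its point is that $n$ is small compared with $m$.

\begin{prop}\label{prop:weights}
For every $\delta$ in $(0,1]$ there exist $m,n,H$ in $\nat$ with $n\le\delta m$ and a local, uniformly continuous map $w=(w_v)_{v\in X}:\FS\to\ell^1(X)$ such that:
\begin{enumerate}
\item $0\le w_v\le1$ and $\sum_vw_v\le n$.
\item Every $w_v$ has speed at most $1/m$.
\item For every $\gamma$ there are $v$ in $X$ and $t$ in $[-H,H]$ with $w_v(\phi_t\gamma)\ge1/4$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: Models.} For $m$ in $\nat$ a \emph{model} is the restriction of a discrete path to $[-3m,3m]$. Its base point is its value at $0$. Put $\ell:=5(C+2)m$. There is $c\ge1$, depending only on $C$ and the degree of $X$, such that at most $e^{cm}$ models have their base point in a given ball of radius $6\ell$.

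We choose $\eta$ in $(0,1/56)$ with $(56\eta)^{\delta/4}\le e^{-4c}$, and let $p,R$ be as in Proposition \ref{prop:smooth}. We then fix $m\ge\max(R,2/\delta)$ and set $n:=\lfloor\delta m\rfloor$. Since $n\ge\delta m/2$, we have
\begin{equation}\label{eq:eta}
2^n(14\eta)^{n/2}=(56\eta)^{n/2}\le e^{-4cm}\ .
\end{equation}

For tame $\gamma$ we define $M(\gamma)$ in $\ell^1(X)$ by
\[
M(\gamma)(v):=\max_{|s|\le m}\ \frac1{2m}\int_{s-m}^{s+m}p(\phi_t\gamma)(v)\,dt\ .
\]
Then $1\le\|M(\gamma)\|\le2$. For $|s|\le m$ the function $M(\phi_s\gamma)$ is supported within distance $\ell$ of $\gamma(0)$. Directly from the definition we have
\begin{align}
M(\gamma)&\le\max\big(M(\phi_s\gamma),M(\phi_{-s}\gamma)\big)\qquad\text{for }0\le s\le m\ ,\label{eq:persist}\\
\|M(\gamma)-M(\gamma')\|&\le\frac1{2m}\int_{-2m}^{2m}\|p(\phi_t\gamma)-p(\phi_t\gamma')\|\,dt\ .\label{eq:Mcont}
\end{align}
Since $M(\gamma)$ depends only on $\gamma|_{[-3m,3m]}$, every model $a$ determines a function $M_a$. For $\gamma$ in $\FS$ we have $\mathbb{E}\|M(\gamma^\sharp)-M(\gamma)\|\le\eta$ by \eqref{eq:Mcont}. Hence some model $a$ satisfies $\|M(\gamma)-M_a\|\le\eta$.

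Normalizing the functions $(2\eta-\|M(\gamma)-M_a\|)_+$ thus gives a partition of unity $(\psi_a)_a$ on $\FS$. We say that $a$ is \emph{active} at $\gamma$ if $\psi_a(\gamma)>0$. If $a$ is active at $\phi_s\gamma$ with $|s|\le m$, then the supports of $M_a$ and $M(\phi_s\gamma)$ meet. So the base point of $a$ lies within $2\ell$ of $\gamma(0)$. In particular the number of active models is uniformly bounded, and $\gamma\mapsto(\psi_a(\gamma))_a$ is uniformly continuous in the $\ell^1$-norm.

\emph{Step 2: Ranks.} Choose $Q\ge2n$ such that every $\ell$-ball has at most $\eta Q$ points. We set
\[
\Omega_a:=\{(v,z)\in X\times\nat\ :\ z\le QM_a(v)\}\ .
\]
Then $Q/2\le|\Omega_a|\le2Q$. A triple of models $(a,b,b')$ is called \emph{tight} if the base points of $b$ and $b'$ lie within $4\ell$ of that of $a$, and
\[
\|(M_a-\max(M_b,M_{b'}))_+\|\le6\eta\ .
\]
For a tight triple, allowing for rounding at each vertex, we have
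\begin{equation}\label{eq:tight}
|\Omega_a\setminus(\Omega_b\cup\Omega_{b'})|\le7\eta Q\le14\eta|\Omega_a|\ .
\end{equation}

Choose an integer $\Lambda\ge4Q^2e^{4cm}$. We claim that one can give every point of $X\times\nat$ a \emph{rank} in $\{1,\dots,\Lambda\}$ such that every tight triple has the following property:
\begin{enumerate}
\item[$(*)$] The ranks on $\Omega_a$ are distinct, and at least half of the $n$ points of smallest rank in $\Omega_a$ belong to $\Omega_b\cup\Omega_{b'}$.
\end{enumerate}

To see this, choose the ranks independently and uniformly. Two ranks on $\Omega_a$ coincide with probability at most $e^{-4cm}$. Conditionally on distinctness, the $n$ points of smallest rank are a uniform sample without replacement. By \eqref{eq:tight}, more than half of them miss $\Omega_b\cup\Omega_{b'}$ with probability at most $2^n(14\eta)^{n/2}$. By \eqref{eq:eta}, $(*)$ fails with probability at most $2e^{-4cm}$.

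This event depends only on the ranks on $\Omega_a$. It is therefore independent of the collection of events for those triples whose first base point is more than $2\ell$ away from that of $a$. There are at most $e^{3cm}$ other triples, including the given one. We have $e\cdot2e^{-4cm}\cdot e^{3cm}\le1$. By the Lov\'asz local lemma \cite[Cor.~5.1.2]{AS}, $(*)$ can be arranged for any finite set of tight triples. The claim follows from the compactness of $\{1,\dots,\Lambda\}^{X\times\nat}$.

\emph{Step 3: Weights.} We fix such ranks. Let $\Phi_a$ be the set of the $n$ points of smallest rank in $\Omega_a$, and let $\theta_a$ be the largest rank in $\Phi_a$. Let $w^0_v(\gamma)$ be the sum of $\psi_a(\gamma)$ over all $a$ such that $\Phi_a$ meets $\{v\}\times\nat$. We define
\[
w(\gamma):=\frac1{2m}\int_{-m}^mw^0(\phi_t\gamma)\,dt\ .
\]
This map is local and uniformly continuous, and it satisfies (1) and (2).

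For (3) we fix $\gamma$. Let $\theta(t)$ be the minimum of $\theta_a$ over the models active at $\phi_t\gamma$. Starting at $0$, we move by at most $m$ to a time with smaller $\theta$ for as long as this is possible. We reach a time $t$ with $|t|\le H:=\Lambda m$ and $\theta(t)\le\theta(t+s)$ for all $|s|\le m$. Let $a$ be active at $\phi_t\gamma$ with $\theta_a=\theta(t)$.

Let $0\le s\le m$, and let $b$ and $b'$ be active at $\phi_{t+s}\gamma$ and $\phi_{t-s}\gamma$, respectively. By \eqref{eq:persist} the triple $(a,b,b')$ is tight. So at least half of $\Phi_a$ lies in $\Omega_b\cup\Omega_{b'}$. These points have rank at most $\theta_a\le\min(\theta_b,\theta_{b'})$. Hence they lie in $\Phi_b\cup\Phi_{b'}$. Averaging over $b$ and $b'$ with the partition of unity gives
\[
\sum_{(v,z)\in\Phi_a}\big(w^0_v(\phi_{t+s}\gamma)+w^0_v(\phi_{t-s}\gamma)\big)\ge\frac n2\ .
\]
Integration over $s$ yields $\sum_{(v,z)\in\Phi_a}w_v(\phi_t\gamma)\ge n/4$. Since $|\Phi_a|=n$, this implies (3).
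\end{proof}

\section{Decomposition of the flow space}\label{sec:decomposition}

In this section we use the weights to cut $\FS$ into three pieces. Simplices carry the $\ell^1$-metric.

\begin{theorem}\label{thm:decomposition}
For all $C,\alpha$ in $\nat$ there exists $N$ with the following property. For every $j$ in $\nat$ there are a uniformly continuous map $\rho=(\rho_0,\rho_1,\rho_2):\FS_C\to\Delta^2$ of speed at most $1/\alpha$ and local maps $q_0,q_1,q_2:\FS_C\to\Prob(X)$ such that:
\begin{enumerate}
\item $q_e$ is uniformly continuous on $W_e:=\{\rho_e>0\}$.
\item For $e=0,1$ the map $q_e$ is constant on every flow segment contained in $W_e$.
\item $q_2$ has speed at most $1/j$ on every flow segment contained in $W_2$, and every $q_2(\gamma)$ is supported on at most $N$ points.
\end{enumerate}
\end{theorem}

We need the following construction. Let $f:\FS\to[0,\infty)$ be bounded and uniformly continuous, and let $T>0$. If $\int_{-T}^0f(\phi_s\gamma)\,ds\ge1$, then we define the \emph{stopping measure} $\nu_\gamma$, a probability measure on $[-T,0]$, by
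\[
\nu_\gamma([-t,0]):=\min\Big(1,\int_{-t}^0f(\phi_s\gamma)\,ds\Big)\ .
\]

\begin{lem}\label{lem:stop}\mbox{}
\begin{enumerate}
\item Where defined, $\|\nu_\gamma-\nu_{\gamma'}\|\le2\int_{-T}^0|f(\phi_s\gamma)-f(\phi_s\gamma')|\,ds$.
\item If $f$ vanishes on $\phi_{[0,t]}\gamma$ and both measures are defined, then $\nu_{\phi_t\gamma}$ is the translate of $\nu_\gamma$ by $-t$.
\item If $\nu_\gamma$ is defined for all $\gamma$, then $q(\gamma):=\gamma_*\nu_\gamma$ is a local, uniformly continuous map to $\Prob(X)$. It is constant on flow segments on which $f$ vanishes.
\end{enumerate}
\end{lem}

\begin{proof}
The density of $\nu_\gamma$ is $s\mapsto f(\phi_s\gamma)$, cut off when its mass reaches $1$. On the shorter of the two resulting intervals the densities differ by at most the integral in (1). The remaining mass of the other measure obeys the same bound. This shows (1). Assertion (2) is immediate from the definition. Assertion (3) follows from (1), (2) and the boundedness of the densities.
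\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decomposition}]
Put $b:=36\alpha$ and apply Proposition \ref{prop:weights} with $\delta:=1/(256b)$. We set $N:=32n$. Let $j$ be given, and let $T\ge32$ be large.

\emph{Weights which persist.} We define
\[
u_v(\gamma):=\Big(\frac1T\int_{-T}^0w_v(\phi_s\gamma)\,ds-\frac1{32}\Big)_+\ ,\qquad\sigma_2:=\min\big(1,(64\|u\|-1)_+\big)\ .
\]
At most $N$ coordinates of $u(\gamma)$ are non-zero, and each coordinate has speed at most $1/T$. So $u$ has speed at most $2N/T$. We set $q_2:=u/\|u\|$ where $\sigma_2>0$, and we let $q_2(\gamma)$ be the point mass at $\gamma(0)$ elsewhere. We fix $T$ so large that $\sigma_2$ has speed at most $1/b$ and $q_2$ has speed at most $1/j$ on $\{\sigma_2>0\}$.

\emph{Marked times.} Put $f_v:=(1/8-w_v)_+$ and $a_v(\gamma):=\int_{-T}^0f_v(\phi_s\gamma)\,ds$. Where $a_v\ge1$, let $\tau_v(\gamma)\in[-T,0]$ be the mean of the stopping measure of $f_v$. We set
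\[
\chi_v:=\min\big(1,(16w_v-3)_+,(a_v-1)_+\big)\ .
\]
The \emph{marked times} of $\gamma$ are the numbers $t+\tau_v(\phi_t\gamma)$ for the pairs $(t,v)$ with $\chi_v(\phi_t\gamma)>0$. With the supremum taken over these pairs, and $\sup\emptyset:=0$, we define
\[
\zeta(\gamma):=\sup_{t,v}\ \min\Big(\chi_v(\phi_t\gamma),\big(1-|t+\tau_v(\phi_t\gamma)|/b\big)_+\Big)\ .
\]
Only $|t|\le T+b$ contributes, so $\zeta$ is uniformly continuous by Lemma \ref{lem:stop}(1). The flow translates the marked times. Hence $\zeta$ has speed at most $1/b$, and $\zeta(\phi_s\gamma)=0$ unless $s$ is within $b$ of a marked time of $\gamma$.

We claim that every flow segment of length $S:=2b+T+m+1$ contains a zero of $\zeta$. For each marked time of $\gamma$ in $[-b,S+b]$ choose a pair $(t,v)$ which produces it. Then $t\in[-b,S+b+T]$ and $w_v(\phi_t\gamma)>3/16$. So $w_v(\phi_s\gamma)\ge1/8$ for $|s-t|\le m/16$. The sets
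\[
[t-m/16,t+m/16]\times\{v\}
\]
are pairwise disjoint. Indeed, if two of them met, then $f_v$ would vanish between the two times, and the marked times would agree by Lemma \ref{lem:stop}(2). At any time at most $8n$ vertices have weight at least $1/8$. Consequently, the number of marked times in $[-b,S+b]$ is at most
\[
\frac{8n(S+2b+T+m)}{m/8}<128\,\delta S=\frac{S}{2b}\ .
\]
Their $b$-neighbourhoods cannot cover $[0,S]$. This proves the claim.

We set $\sigma_0:=(2\zeta-1)_+$. The function $(1-2\zeta)_+$ vanishes where $\sigma_0>0$. By the claim, its integral over any flow segment of length $S+2b$ is at least $b/2\ge1$. Lemma \ref{lem:stop}(3) provides $q_0$.

\emph{The remainder.} The function $\sigma:=\sigma_0+\sigma_2$ has speed at most $3/b$. Suppose that $w_v(\gamma)\ge1/4$. If $a_v(\gamma)\ge2$, then $\chi_v(\gamma)=1$, and $\sigma_0=1$ at the marked time $\tau_v(\gamma)$. Otherwise
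\[
\frac1T\int_{-T}^0w_v(\phi_s\gamma)\,ds\ge\frac18-\frac2T\ge\frac1{16}\ ,
\]
and hence $\sigma_2(\gamma)=1$. By Proposition \ref{prop:weights}(3), every flow segment of length $2H+T$ therefore contains a point with $\sigma\ge1$.

We set $\sigma_1:=(1-2\sigma)_+$. The function $(2\sigma-1)_+$ vanishes where $\sigma_1>0$. Its integral over any flow segment of length $2H+T+2b$ is at least $b/6\ge1$. Lemma \ref{lem:stop}(3) provides $q_1$.

The vector $(\sigma_0,\sigma_1,\sigma_2)$ has norm at least $1/2$ and speed at most $9/b$. By \eqref{eq:normalize} its normalization $\rho$ has speed at most $36/b=1/\alpha$.
\end{proof}

\section{Categories of labelled complexes}\label{sec:labels}

In this section we introduce categories which record an additional, asymptotic control condition. We show an excision lemma and a vanishing lemma for them.

\begin{ddd}
A \emph{control datum} consists of:
\begin{enumerate}
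\item A set $I$ with a filter. The words \emph{almost all} and limits refer to this filter.
\item Sets $Y_i$ with maps $\pi:Y_i\to X$ for $i$ in $I$.
\item A collection of families $(U_i)_i$ of relations on the sets $Y_i$, called \emph{controlled}. It contains the diagonals and is closed under subsets, finite unions, inverses and composition. Membership depends only on $U_i$ for almost all $i$.
\end{enumerate}
\end{ddd}

A \emph{labelled complex} at the index $i$ is a bounded chain complex over $\cO(X)$ with a label $y_s$ in $Y_i$ for every summand $s$ in every degree. We require that the distance from $\pi(y_s)$ to $\supp p_s$ is bounded independently of $s$. We call the summands \emph{cells}. A cell $s'$ is a \emph{face} of $s$ if it is reached from $s$ by a possibly empty chain of non-zero entries of the differential. The \emph{support} of a graded map is the set of pairs $(y_s,y_{s'})$ belonging to its non-zero entries.

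\begin{ddd}\label{def:C}
The dg category $\bC$ of a control datum is defined as follows.
\begin{enumerate}
\item An object is a family of labelled complexes, given for almost all $i$, such that the relations $\{(y_s,y_{s'}):s'\text{ is a face of }s\}$ form a controlled family.
\item A morphism of degree $d$ is a family of graded maps of degree $d$ over $\cO(X)$ whose supports form a controlled family.
\end{enumerate}
We identify families which agree for almost all $i$.
\end{ddd}

The lengths of the complexes and the constants in Definition \ref{def:O} may depend on $i$. This is why we control all iterated faces. The category $\bC$ has shifts and cones, since a chain of faces in the cone of a map uses that map at most once. Hence it defines a stable $\infty$-category. In case (K) we let $E(\bC)$ be the value of $E$ on it.

Let $\bC^0$ be the additive subcategory of complexes concentrated in degree zero. In case (L) transposition defines a duality on $\bC$ and an involution on $\bC^0$, and we set $E(\bC):=\Linf(\bC^0)$.

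The \emph{variation} of a map $F$ on a relation $U$ is $\sup_{(y,y')\in U}\|F(y)-F(y')\|$. A family of maps on the sets $Y_i$ is \emph{slow} if its variation on every controlled family tends to zero.

Let $\varrho_i:Y_i\to\Delta$ be a slow family of maps to a fixed simplex. For a closed subset $F$ of $\Delta$ let $\bC_F$ be the full subcategory of objects for which $\sup_s\mathrm{dist}(\varrho_i(y_s),F)$ tends to zero. In particular $\bC_\emptyset=0$. Let $(F_c)_c$ be a finite closed cover of $\Delta$. For a set $J$ of its indices put $F_J:=\bigcap_{c\in J}F_c$. We order the sets $J$ by reverse inclusion.

\begin{lem}\label{lem:excision}
We have $\colim_{J\ne\emptyset}E(\bC_{F_J})\simeq E(\bC)$.
\end{lem}

\begin{proof}
By induction it suffices to show that $F\mapsto E(\bC_F)$ sends a union $F=F'\cup F''$ of closed sets to a push-out. For this we show that
\begin{equation}\label{eq:quot}
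\bC_{F'}/\bC_{F'\cap F''}\to\bC_F/\bC_{F''}
\end{equation}
is an equivalence. By compactness of $\Delta$ we have $\bC_{F'}\cap\bC_{F''}=\bC_{F'\cap F''}$.

Let $B$ be in $\bC_F$. Take the cells whose image under $\varrho_i$ is at least as close to $F'$ as to $F''$, together with their faces. They span a subcomplex in $\bC_{F'}$ with quotient in $\bC_{F''}$. So \eqref{eq:quot} is essentially surjective.

Consider a chain map from an object of $\bC_{F''}$ to an object of $\bC_{F'}$. It factors through the subcomplex spanned by the cells which it hits and their faces. This subcomplex lies in $\bC_{F'\cap F''}$. By the calculus of fractions for Verdier quotients, \eqref{eq:quot} is fully faithful.

In case (L) we apply these arguments in degree zero. There every set of cells spans a direct summand, and the factorization works for maps in both directions. So the inclusions are Karoubi filtrations, compatible with the involution, and their quotients are equivalent.
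\end{proof}

\begin{lem}\label{lem:vanish}
Assume that there are $N$ and a slow family $q_i:Y_i\to\Prob(X)$ such that:
\begin{enumerate}
\item Every $q_i(y)$ is supported on at most $N$ points.
\item For each $i$ these points are at uniformly bounded distance from $\pi(y)$.
\end{enumerate}
Then $E(\bC)\simeq0$.
\end{lem}

\begin{proof}
Let $q_{(1)}\ge q_{(2)}\ge\dots$ be the masses of $q_i(y)$. The numbers $c\,(q_{(c)}-q_{(c+1)})$ for $c=1,\dots,N$ define a slow family of maps to $\Delta^{N-1}$. Let $F_c$ be the set where the $c$-th coordinate is at least $1/N$. By Lemma \ref{lem:excision} it suffices to show that $E(\bC_F)\simeq0$ for every closed subset $F$ of some $F_c$.

For an object of $\bC_F$ and almost all $i$, all labels satisfy $q_{(c)}-q_{(c+1)}\ge1/(2N^2)$. So the set of the $c$ points of largest mass is well-defined. Let $\lambda_s$ be the point mass at the least element of this set for the label $y_s$. By slowness, for almost all $i$ every non-zero entry of a differential or a morphism joins cells with $\lambda_s=\lambda_{s'}$.

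We define an endofunctor $\mathcal{S}$ of $\bC_F$. It replaces a cell $s$ by copies $(s,z)$ for integers $z\ge0$, with the same label and with position
\[
\Big(\frac{t_sp_s+z\lambda_s}{t_s+z},\ t_s+z\Big)\ .
\]
On matrices it acts diagonally in $z$. By (2) the result is a locally finite family over a Rips complex. For a non-zero entry $(s,s')$, the measures attached to $(s,z)$ and $(s',z)$ differ by at most
\[
\frac{t_s}{t_s+z}\|p_s-p_{s'}\|+\frac{2|t_s-t_{s'}|}{t_s+z}\ .
\]
This tends uniformly to zero as $t_s+z\to\infty$. So $\mathcal{S}$ is well-defined. The measures attached to $(s,z)$ and $(s,z+1)$ differ by at most $2/(t_s+z)$. Hence the shift in $z$ is a natural isomorphism $\mathrm{id}\oplus\mathcal{S}\cong\mathcal{S}$, which is compatible with the involution in case (L). It follows that the identity of $\pi_*E(\bC_F)$ is zero.
\end{proof}

\section{Forgetting the labels}\label{sec:forget}

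We now define the control datum which receives the transfer. Let $I:=\nat^3$, with elements $i=(k,j,l)$. A statement holds for almost all $i$ if it holds for all large $k$, all $j$ large in terms of $k$, and all $l$ large in terms of $k$ and $j$.

Let $Y_i$ be the set of unordered pairs $\{\gamma_1,\gamma_2\}$ of not necessarily distinct points of $\FS_{2k}$ with $d(\gamma_1(0),\gamma_2(0))\le2l+4k$. The map $\pi$ selects the smaller of $\gamma_1(0)$ and $\gamma_2(0)$. Pairs are only needed in $L$-theory.

At the index $i$ we call $\gamma$ and $\gamma'$ \emph{$\kappa$-related} if
\[
d_{\FS}(\phi_t\gamma,\gamma')\le\kappa k/l\qquad\text{for some }|t|\le\kappa\ .
\]
Two pairs are $\kappa$-related if their members can be matched in this way. A family of relations is controlled if, for some $\kappa$ and almost all $i$, it relates only $\kappa$-related pairs. This is a control datum since $\phi_t$ is $e^{|t|}$-Lipschitz. Let $\bP$ be its dg category.

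For a sequence of spectra or categories we write $\prod'_k:=\colim_{k_0}\prod_{k\ge k_0}$. Since $E$ preserves filtered colimits, there are natural maps $E(\prod'_k-)\to\prod'_kE(-)$. Forgetting the labels therefore induces a map
\[
\mathrm{fg}:E(\bP)\to\textstyle\prod'_k\prod'_j\prod'_lE(\cO(X))\ .
\]

\begin{prop}\label{prop:forget}
The map $\mathrm{fg}$ is zero.
\end{prop}

\begin{proof}
For every $(k,j)$ we apply Theorem \ref{thm:decomposition} with $C=2k$ and $\alpha=k$. We first extend its data to pairs, using six \emph{colours} $(e,\pm)$ with $e=0,1,2$. Order the members of $y=\{\gamma_1,\gamma_2\}$ such that $\rho_e(\gamma_1)\ge\rho_e(\gamma_2)$, breaking ties arbitrarily, and set
\begin{align*}
\varrho_{(e,+)}(y)&:=\tfrac12\big(\rho_e(\gamma_1)-\rho_e(\gamma_2)\big)\ ,&q_{(e,+)}(y)&:=q_e(\gamma_1)\ ,\\
\varrho_{(e,-)}(y)&:=\rho_e(\gamma_2)\ ,&q_{(e,-)}(y)&:=\tfrac12\big(q_e(\gamma_1)+q_e(\gamma_2)\big)\ .
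\end{align*}
Then $\varrho$ maps $Y_i$ to $\Delta^5$. We call the colours with $e=0,1$ \emph{short} and the other two \emph{long}.

Let $o(1)$ denote a quantity which tends to zero as $l\to\infty$ with $k,j,\kappa$ fixed. On $\kappa$-related pairs $\varrho$ varies by at most $6\kappa/k+o(1)$. So $\varrho$ is slow.

Assume that $y,y'$ are $\kappa$-related and $\varrho_c(y)\ge1/7$ for $c=(e,\pm)$. Let $k$ be large in terms of $\kappa$, and $l$ be large. The members of $y$ used in $q_c(y)$ have $\rho_e\ge1/7$. They stay in $W_e$ when flowing for time $\kappa$, and they are matched with the members used in $q_c(y')$. Theorem \ref{thm:decomposition} gives
\begin{equation}\label{eq:variation}
\|q_c(y)-q_c(y')\|\le\begin{cases}o(1)&c\text{ short}\ ,\\ \kappa/j+o(1)&c\text{ long}\ .\end{cases}
\end{equation}

Let $F_c$ be the subset of $\Delta^5$ where the coordinate $c$ is at least $1/6$, and put $\bP_J:=\bP_{F_J}$. For every set $J$ of colours we define two more kinds of categories by Definition \ref{def:C}, with the same label sets.
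\begin{enumerate}
\item $\bR_{k,j,J}$ is indexed by $l$. A family is controlled if the variation of $q_c$ tends to zero for every short $c$ in $J$.
\item $\bQ_{k,J}$ is indexed by $(j,l)$ with the iterated filter. A family is controlled if it is controlled for $\bR_{k,j,J}$ for all large $j$, and the variation of $q_c$ tends to zero for every long $c$ in $J$.
\end{enumerate}
The size of the support of $q_c$ is bounded in terms of $k$ for long $c$, and in terms of $(k,j)$ for short $c$. By Lemma \ref{lem:vanish} we have $E(\bQ_{k,J})\simeq0$ if $J$ contains a long colour, and $E(\bR_{k,j,J})\simeq0$ if $J$ contains a short colour.

By \eqref{eq:variation} we have functors $\bP_J\to\prod'_k\bQ_{k,J}$, and by definition we have functors $\bQ_{k,J}\to\prod'_j\bR_{k,j,J}$. They only relax control conditions, so they are strictly natural in $J$, including $J=\emptyset$. By Lemma \ref{lem:excision} the map $\mathrm{fg}$ factors through
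\[
E(\bP)\simeq\colim_{J\ne\emptyset}E(\bP_J)\to\colim_{J\ne\emptyset}{\textstyle\prod'_k}E(\bQ_{k,J})\xrightarrow{\ !\ }\colim_{J\ne\emptyset}{\textstyle\prod'_k\prod'_j}E(\bR_{k,j,J})\ .
\]
The middle diagram vanishes unless $J$ consists of short colours. This condition passes to subsets of $J$, so the diagram is left Kan extended from the subposet of such $J$. The last diagram vanishes on this subposet. Hence the marked map is zero.
\end{proof}

\section{Spaces of finite paths}\label{sec:fibres}

In this section we construct the fibres of the transfer. We fix an index $i=(k,j,l)$. Let $x$ be in $X$ and $h$ be an integer with $0\le h\le2k$.

\begin{ddd}
Let $Z(x,h)$ be the space of step functions $\gamma:[-l,l)\to X$ such that
\[
\var(\gamma;[s,t])\le t-s+2k\ ,\qquad\var(\gamma;[s,l))+d(\gamma(l-),x)\le l-s+h
\]
for all $-l\le s\le t\le l$. It has the topology of convergence in measure.
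\end{ddd}

We regard its points as elements of $\FS_{2k}$ by constant extension on both sides. The triangle inequality gives
\begin{equation}\label{eq:inclusion}
Z(x,h)\subseteq Z(x',h')\qquad\text{if }d(x,x')\le h'-h\ .
\end{equation}

Divide $[-l,l)$ into $2l^2$ slots of length $1/l$. By reading all slots simultaneously we identify step functions $[-l,l)\to X$ with step functions $[0,1)\to X^{2l^2}$. The latter form the realization of the simplicial set $[d]\mapsto(X^{2l^2})^{d+1}$. The barycentric coordinates are the lengths of the steps. We label every non-degenerate simplex by its barycentre.

\begin{lem}\label{lem:cells}
$Z(x,h)$ is a finite subcomplex of dimension at most $2l+2k$. Its closed simplices have $d_{\FS}$-diameter at most $\kappa_0k/l$ for an absolute constant $\kappa_0$.
\end{lem}

\begin{proof}
An open simplex prescribes the successive values, the slot of each jump, the jumps at the left ends of slots, and the weak order of the relative positions of all jumps in their slots. The defining inequalities compare integers with differences of jump times, or with their distances to $l$. So $Z(x,h)$ is a union of open simplices. It is closed since merging jumps does not increase the variation. There are at most $2l+2k$ jumps, and all values lie within $2l+2k$ of $x$. This gives the first assertion.

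Inside a closed simplex each jump moves by at most $1/l$, and there are at most $2k+1$ jumps in a unit interval. The constant extensions contribute at most $2e^{-l}$. This gives the second assertion.
\end{proof}

Let $\mathsf{C}(x,h)$ be the cellular chain complex of $Z(x,h)$. A collection of graded maps between such complexes is \emph{uniformly controlled} if there is one $\kappa$, independent of the index and of all other parameters, such that non-zero entries join $\kappa$-related labels. The inclusions \eqref{eq:inclusion} preserve labels.

\begin{lem}\label{lem:fibre}\mbox{}
\begin{enumerate}
\item $Z(x,h)$ is contractible.
\item The inclusions $\mathsf{C}(x,h)\to\mathsf{C}(x,h+1)$ for $0\le h<2k$ have augmentation preserving homotopy inverses such that the inverses and the homotopies are uniformly controlled.
\end{enumerate}
\end{lem}

\begin{proof}
For $r\ge0$ we continue a path by the value $x$ and shift it:
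\[
(\Theta_r\gamma)(t):=\begin{cases}\gamma(t+r)&t+r<l\ ,\\x&t+r\ge l\ .\end{cases}
\]
Let $\gamma$ be in $Z(x,h)$ and $r>0$. For $s\le l-r$ the second defining inequality gives $\var(\Theta_r\gamma;[s,l))\le l-r-s+h$. There are no jumps after $l-r$. Since $h\le2k$, it follows that $\Theta_r$ preserves $Z(x,h)$, and that $\Theta_1$ maps $Z(x,h+1)$ to $Z(x,h)$. The map $\Theta$ is continuous in $(r,\gamma)$, $\Theta_0$ is the identity, and $\Theta_{2l}$ is constant. This shows (1).

The map $\Theta_1$ is simplicial. It is an inverse of the inclusion, and $(\Theta_r)_{r\in[0,1]}$ provides both homotopies. We have $d_{\FS}(\Theta_r\gamma,\phi_r\gamma)\le2e^{1-l}$ for $r\le1$. Subdivide $[0,1]$ at the multiples of $1/l$ and apply cellular approximation to the homotopies, relative to the ends. The usual induction over cells can be carried out inside the smallest subcomplex containing the original image of each closed cell. By Lemma \ref{lem:cells} the resulting chain homotopies are uniformly controlled.
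\end{proof}

\section{The transfer in $K$-theory}\label{sec:K}

In this section we prove Theorem \ref{thm:main} in case (K). For a summand $s$ of an object of $\cO(X)$ let $x_s$ be the least point of $\supp p_s$.

The complexes $\mathsf{C}(x,h)$ are strictly functorial for the inclusions \eqref{eq:inclusion}. We use a filtered version $\cO^{\mathrm{fil}}$ of $\cO(X)$ to take advantage of this. Its objects are pairs $(M,h)$ of an object $M$ of $\cO(X)$ and a bounded integer-valued function $h$ on its summands. A morphism $(M,h)\to(M',h')$ is a morphism of $\cO(X)$ whose non-zero entries satisfy
\[
d(x_s,x_{s'})\le h'(s')-h(s)\ .
\]
The identity matrix gives morphisms $v:(M,h)\to(M,h+1)$. Let $\mathcal{N}$ be the thick subcategory of $\Ch(\cO^{\mathrm{fil}})$ generated by their cones.

\begin{lem}\label{lem:rees}
Forgetting $h$ induces an equivalence $\Ch(\cO^{\mathrm{fil}})/\mathcal{N}\simeq\Ch(\cO(X))$.
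\end{lem}

\begin{proof}
We have
\[
\colim_z\mathrm{Hom}_{\cO^{\mathrm{fil}}}\big((M,h),(M',h'+z)\big)=\mathrm{Hom}_{\cO(X)}(M,M')\ .
\]
So the ind-object $\colim_z(M',h'+z)$ is right orthogonal to $\mathcal{N}$. The cone of the map from $(M',h')$ to it lies in $\mathrm{Ind}(\mathcal{N})$. Hence this ind-object computes the mapping spectra to $(M',h')$ in the quotient. The functor is thus fully faithful on generators, and its image contains $\cO(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in case {\rm(K)}]
For $M=(A_s)_s$ and indices with $k\ge\sup|h|$ we set
\[
\tr(M,h)_i:=\bigoplus_sA_s\otimes\mathsf{C}(x_s,k+h(s))\ .
\]
The cell given by $s$ and a simplex with barycentre $\gamma$ has position $(p_s,t_s)$ and label $\{\gamma,\gamma\}$. By Lemma \ref{lem:cells} this is an object of $\bP$. On morphisms we tensor each entry with the inclusion \eqref{eq:inclusion}. Taking total complexes we obtain a dg functor $\tr:\Ch(\cO^{\mathrm{fil}})\to\bP$.

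By Lemma \ref{lem:fibre}(2) it sends every morphism $v$ to a homotopy equivalence in $\bP$. By Lemma \ref{lem:rees} it descends to an exact functor of stable $\infty$-categories $\Ch(\cO(X))\to\bP$.

After forgetting the labels, the augmentations define a natural transformation from $\tr$ to the diagonal functor. It is an equivalence by Lemma \ref{lem:fibre}(1). Consequently the composition
\[
E(\cO(X))\xrightarrow{\tr}E(\bP)\xrightarrow{\mathrm{fg}}\textstyle\prod'_k\prod'_j\prod'_lE(\cO(X))
\]
is the diagonal, which is injective on homotopy groups. It is zero by Proposition \ref{prop:forget}. Hence $E(\cO(X))\simeq0$, and Lemma \ref{lem:graph} applies.
\end{proof}

\section{The transfer in $L$-theory}\label{sec:L}

In this section we treat case (L). We first reduce to quadratic forms.

Let $\cO_d$ be the variant of $\cO(X)$ in which summands have an additional position $z_s$ in $\Z^d$. Local finiteness is required for each $(x,t,z)$, and $|z_s-z_{s'}|$ must be bounded on the non-zero entries of a morphism. The subcategories of objects whose last coordinate is bounded below, or above, have Eilenberg swindles given by translation. Their intersection is equivalent to $\cO_{d-1}$. The resulting Karoubi filtrations give $E(\cO_d)\simeq\Sigma^dE(\cO(X))$ in both cases (K) and (L).

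By periodicity it therefore suffices to show that $\Linf_0(\cO_d)=0$ for all $d\ge0$. We know that $K(\cO_d)\simeq0$ from Section \ref{sec:K}. By the Rothenberg sequences \cite{RanL} we have $\Linf_0(\cO_d)=L^h_0(\cO_d)$. So every class is represented by a form $\psi:M\to M^*$ with $\psi+\psi^*$ invertible.

Sections \ref{sec:labels} and \ref{sec:forget} hold with $\cO_d$ in place of $\cO(X)$, the coordinate $z_s$ being carried along unchanged. From now on $\bP$ denotes this version.

We use quadratic Poincar\'e complexes and algebraic surgery as in \cite[\S1]{RanA}. These constructions only involve duals and cones, so they make sense in $\bP$. The next lemma deals with the unbounded lengths of its objects.

\begin{lem}\label{lem:surgery}
Let $B$ be in $\bP$ and let $\Psi:B\to B^*$ be a chain map such that $\Psi+\Psi^*$ is a homotopy equivalence in $\bP$. Then the family of classes $[B_i,\Psi_i]$ in $\Linf_0(\cO_d)$ lies in the image of $\mathrm{fg}$.
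\end{lem}

\begin{proof}
The pair $(B,\Psi)$ is a $0$-dimensional quadratic Poincar\'e complex. Let $B_{<0}$ be the subcomplex in negative degrees. Its dual lies in positive degrees, so $\Psi$ restricts to zero on it. Surgery on $B_{<0}$ gives a cobordant Poincar\'e complex $(B',\Psi')$ in $\bP$ with
\[
B'\simeq\mathrm{cone}\big(B_{<0}\to\mathrm{fib}(B\to(B_{<0})^*)\big)\ .
\]
By Poincar\'e duality the fibre is equivalent to $(B/B_{<0})^*$. So we can assume that $B'$ is concentrated in degrees $\le0$.

Now $(B')^*$ is concentrated in degrees $\ge0$. Hence the duality equivalence $B'\to(B')^*$ factors through the projection $a:B'\to B'_0$ onto the degree zero part. We obtain a chain map $b:B'_0\to B'$ with $ba\simeq\mathrm{id}$. Homotopic maps in $\bP^0$ are equal, so $ab$ is an idempotent. The complex $B'$ is equivalent to the object $(B'_0,ab)$ of the idempotent completion of $\bP^0$, and $b^*\Psi'$ is a non-singular quadratic form on this object.

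This form defines a class in $\Linf_0(\bP^0)$. The construction involves finitely many identities between morphisms of $\bP$, and they hold at almost all indices. Hence $\mathrm{fg}$ sends this class to $([B_i,\Psi_i])_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in case {\rm(L)}]
Put $\mathsf{C}_x:=\mathsf{C}(x,k)$. For $d(x,y)\le k$ let $c_{yx}:\mathsf{C}_x\to\mathsf{C}_y$ be the inclusion into $\mathsf{C}(y,k+d(x,y))$, followed by $d(x,y)$ of the homotopy inverses from Lemma \ref{lem:fibre}. These maps preserve augmentations, and $c_{xx}=\mathrm{id}$.

Fix an integer $R$, let $k\ge2R$, and let $x,y,z$ range over the triples of diameter at most $R$. Then the maps $c_{yx}$ are uniformly controlled, and there are uniformly controlled homotopies
\begin{equation}\label{eq:cocycle}
c_{zy}c_{yx}\simeq c_{zx}\ .
\end{equation}
Indeed, after composition with the controlled equivalence $\mathsf{C}_z\to\mathsf{C}(z,k+2R)$ both sides are homotopic to the inclusion.

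Let $\mathsf{D}_x$ be the endomorphism complex of $\mathsf{C}_x$. It has a basis indexed by ordered pairs of simplices, which we label by the unordered pairs of their barycentres. The graded symmetric pairing $\langle a,a'\rangle:=\mathrm{str}(aa')$ given by the supertrace defines a label preserving chain isomorphism $\omega_x:\mathsf{D}_x\to\mathsf{D}_x^*$. We define
\[
e_{yx}:\mathsf{D}_x\to\mathsf{D}_y\ ,\qquad e_{yx}(a):=c_{yx}\,a\,c_{xy}\ .
\]
These maps also satisfy \eqref{eq:cocycle}, with uniform control in the sense of pairs. The trace property gives $\langle e_{yx}a,a'\rangle=\langle a,e_{xy}a'\rangle$.

Let $(M,\psi)$ be a non-singular quadratic form in $\cO_d$ with $M=(A_s)_s$, and put $\varphi:=\psi+\psi^*$. We define an object $B$ of $\bP$ and a chain map $\Psi:B\to B^*$ by
\[
B_i:=\bigoplus_sA_s\otimes\mathsf{D}_{x_s}\ ,\qquad\Psi_{s's}:=\psi_{s's}\otimes\omega_{x_{s'}}e_{x_{s'}x_s}\ .
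\]
By the trace property $\Psi+\Psi^*$ has the entries $\varphi_{s's}\otimes\omega_{x_{s'}}e_{x_{s'}x_s}$. The map with entries $(\varphi^{-1})_{s's}\otimes e_{x_{s'}x_s}\omega_{x_s}^{-1}$ is a homotopy inverse of it in $\bP$. To see this, apply the homotopies \eqref{eq:cocycle} to each term of the two matrix products. So Lemma \ref{lem:surgery} applies.

We now forget the labels. Let $\iota_x:\Z\to\mathsf{C}_x$ be given by a vertex and $\epsilon_x$ be the augmentation. By Lemma \ref{lem:fibre}(1) the map $\Z\to\mathsf{D}_x$ sending $1$ to $\iota_x\epsilon_x$ is a chain equivalence. Since the maps $c_{yx}$ preserve augmentations, we have
\[
\langle e_{yx}(\iota_x\epsilon_x),\iota_y\epsilon_y\rangle=1\ .
\]
The induced chain equivalence $M\to B_i$ therefore pulls $\Psi_i$ back to $\psi$. Thus $[B_i,\Psi_i]=[M,\psi]$ for almost all $i$. By Lemma \ref{lem:surgery} and Proposition \ref{prop:forget} this constant family is zero. Hence $[M,\psi]=0$.
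\end{proof}

\begin{remark}\label{rem:cstar}
Let $\bA$ be the category of finite-dimensional Hilbert spaces. The proof also works if one only admits matrices which define bounded operators. Indeed, a matrix of finite propagation is bounded exactly if its blocks between vertices of $X$ are uniformly bounded. For a fixed index $i$ the integer matrices above can be chosen from a finite set, since $X$ has only finitely many isomorphism types of balls of a given radius. Restriction to sets of cells and the swindles preserve boundedness, too.

However, we have no bound on the norms of the differentials and homotopies as $i$ varies. A product of $C^*$-categories only contains bounded families. So the transfer is the step which is not available for topological $K$-theory.
\end{remark}

\section{Applications}

\begin{proof}[Proof of Theorem \ref{thm:borel}]
We use the standard deduction from bounded surgery theory, compare \cite{GTY}. Let $n:=\dim M$ and let $X$ be a maximal $1$-separated subset of $M$. It has bounded geometry. Let $\bA$ be the category of finitely generated free abelian groups.

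By uniform contractibility, the left-hand side of \eqref{eq:lf} is $H^{\mathrm{lf}}_*(M;E(\bA))$ \cite{HR}. Since $M$ is contractible, Poincar\'e duality identifies this group with $\pi_{*-n}E(\bA)$. Theorem \ref{thm:main} thus gives
\[
K_*(\bV(X))=0\quad\text{for }*<n\ ,\qquad\Linf_{n+1}(\bV(X))\cong L_1(\Z)=0\ .
\]
By the Rothenberg sequences also $L^h_{n+1}(\bV(X))=0$.

The manifold $M$ is uniformly simply connected and $n\ge5$. So we have the bounded surgery exact sequence of Ferry and Pedersen \cite{FP}
\[
L^h_{n+1}(\bV(X))\to\mathcal{S}^h_{\mathrm{bd}}(M)\to[M,G/\mathrm{Top}]\ .
\]
Its outer terms are trivial. Hence every bounded homotopy equivalence to $M$ is boundedly $h$-cobordant to the identity. The torsion of this $h$-cobordism lies in a quotient of $K_1(\bV(X))=0$. By the bounded $h$-cobordism theorem \cite{FP} it is a bounded product. This shows the first assertion.

For the second one, choose triangulations with simplices of bounded diameter. By induction over skeleta and uniform contractibility, a coarse equivalence is at bounded distance from a bounded homotopy equivalence.
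\end{proof}

Since Theorem \ref{thm:main} applies to disjoint unions, it also yields bounds which do not depend on the graph. We give one example. For a graph $X$ and a principal ideal domain $D$, let $\bV(X)$ have coefficients in the finitely generated free $D$-modules. The \emph{propagation} of a matrix is the supremum of $d(x,y)$ over its non-zero entries.

\begin{kor}
For all $\Delta$ and $R$ there is $R'=R'(D,\Delta,R)$ with the following property. Let $X$ be a finite graph of degree at most $\Delta$, and let $e$ be an idempotent in $\bV(X)$ of propagation at most $R$. Then there are objects $A,A'$ and morphisms $a,b$ of propagation at most $R'$ with $ba=e\oplus\mathrm{id}_A$ and $ab=\mathrm{id}_{A'}$.
\end{kor}

\begin{proof}
Assume that for every $R'$ in $\nat$ there is a counterexample. Let $X$ be the disjoint union of these graphs and $e$ be the sum of the idempotents. The spectrum $K(D)$ is connective and $K_0(D)=\Z$. By \eqref{eq:lf} the group $K_0$ of the idempotent completion of $\bV(X)$ is generated by the images of locally finite $0$-cycles, hence by objects of $\bV(X)$. So $e\oplus\mathrm{id}_A$ is isomorphic to $\mathrm{id}_{A'}$ for some $A,A'$. The isomorphism and its inverse have finite propagation. Restricting them to the counterexample for a large $R'$ gives a contradiction.
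\end{proof}

\begin{thebibliography}{BEKW19}

\bibitem[AS16]{AS} N.~Alon and J.~Spencer. \emph{The probabilistic method}. 4th edition, Wiley, 2016.

\bibitem[Bar03]{Bar} A.~Bartels. Squeezing and higher algebraic $K$-theory. \emph{$K$-Theory} 28, 2003.

\bibitem[BL12]{BL} A.~Bartels and W.~L\"uck. The Borel conjecture for hyperbolic and CAT(0)-groups. \emph{Ann. of Math.} 175, 2012.

\bibitem[BLR08]{BLR} A.~Bartels, W.~L\"uck and H.~Reich. The $K$-theoretic Farrell--Jones conjecture for hyperbolic groups. \emph{Invent. Math.} 172, 2008.

\bibitem[BCG95]{BCG} G.~Besson, G.~Courtois and S.~Gallot. Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative. \emph{Geom. Funct. Anal.} 5, 1995.

\bibitem[Bro97]{Bro} A.~Broder. On the resemblance and containment of documents. In \emph{Compression and Complexity of Sequences}, IEEE, 1997.

\bibitem[Bun19]{Bun} U.~Bunke. Homotopy theory with $*$-categories. \emph{Theory Appl. Categ.} 34, 2019.

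\bibitem[BE20]{BE} U.~Bunke and A.~Engel. Coarse assembly maps. \emph{J. Noncommut. Geom.} 14, 2020.

\bibitem[BEKW19]{BEKW} U.~Bunke, A.~Engel, D.~Kasprowski and C.~Winges. Coarse homology theories and finite decomposition complexity. \emph{Algebr. Geom. Topol.} 19, 2019.

\bibitem[BKW21]{BKW} U.~Bunke, D.~Kasprowski and C.~Winges. On the Farrell--Jones conjecture for localising invariants. arXiv:2111.02490.

\bibitem[Car95]{Car} G.~Carlsson. On the algebraic $K$-theory of infinite product categories. \emph{$K$-Theory} 9, 1995.

\bibitem[CG04]{CG} G.~Carlsson and B.~Goldfarb. The integral $K$-theoretic Novikov conjecture for groups with finite asymptotic dimension. \emph{Invent. Math.} 157, 2004.

\bibitem[CP95]{CP} G.~Carlsson and E.~K.~Pedersen. Controlled algebra and the Novikov conjectures for $K$- and $L$-theory. \emph{Topology} 34, 1995.

\bibitem[DFW03]{DFW} A.~Dranishnikov, S.~Ferry and S.~Weinberger. Large Riemannian manifolds which are flexible. \emph{Ann. of Math.} 157, 2003.

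\bibitem[FJ86]{FJ} F.~T.~Farrell and L.~E.~Jones. $K$-theory and dynamics I. \emph{Ann. of Math.} 124, 1986.

\bibitem[FP95]{FP} S.~Ferry and E.~K.~Pedersen. Epsilon surgery theory. In \emph{Novikov conjectures, index theorems and rigidity}, Vol.~2, Cambridge Univ. Press, 1995.

\bibitem[GTY12]{GTY} E.~Guentner, R.~Tessera and G.~Yu. A notion of geometric complexity and its application to topological rigidity. \emph{Invent. Math.} 189, 2012.

\bibitem[GWY17]{GWY} E.~Guentner, R.~Willett and G.~Yu. Dynamic asymptotic dimension: relation to dynamics, topology, coarse geometry, and $C^*$-algebras. \emph{Math. Ann.} 367, 2017.

\bibitem[HLS02]{HLS} N.~Higson, V.~Lafforgue and G.~Skandalis. Counterexamples to the Baum--Connes conjecture. \emph{Geom. Funct. Anal.} 12, 2002.

\bibitem[HR95]{HR} N.~Higson and J.~Roe. On the coarse Baum--Connes conjecture. In \emph{Novikov conjectures, index theorems and rigidity}, Vol.~2, Cambridge Univ. Press, 1995.

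\bibitem[KR15]{KR} D.~Kasprowski and H.~R\"uping. Long and thin covers for flow spaces. arXiv:1502.05001.

\bibitem[LW00]{LW} E.~Lindenstrauss and B.~Weiss. Mean topological dimension. \emph{Israel J. Math.} 115, 2000.

\bibitem[OAI26a]{OAa} OpenAI. A counterexample to the coarse Novikov conjecture. Preprint, September 2026, github.com/openai/math.

\bibitem[OAI26b]{OAb} OpenAI. Failure of rational injectivity for maximal coarse assembly. Preprint, October 2026, github.com/openai/math.

\bibitem[OAI26c]{OAc} OpenAI. The Bass trace conjecture and the characteristic-zero Kaplansky idempotent conjecture. Preprint, September 2026, github.com/openai/math.

\bibitem[RTY14]{RTY} D.~Ramras, R.~Tessera and G.~Yu. Finite decomposition complexity and the integral Novikov conjecture for higher algebraic $K$-theory. \emph{J. Reine Angew. Math.} 694, 2014.

\bibitem[Ran92a]{RanA} A.~Ranicki. \emph{Algebraic $L$-theory and topological manifolds}. Cambridge Univ. Press, 1992.

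\bibitem[Ran92b]{RanL} A.~Ranicki. \emph{Lower $K$- and $L$-theory}. Cambridge Univ. Press, 1992.

\bibitem[Wei02]{Wei} M.~Weiss. Excision and restriction in controlled $K$-theory. \emph{Forum Math.} 14, 2002.

\end{thebibliography}

\end{document}
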